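# Invariant Peano curves and matings for almost every Collet–Eckmann map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meyer showed that high iterates of a postcritically finite rational map whose Julia set is the sphere have an invariant Peano curve. He asked whether postcritical finiteness can be dropped. We prove that the conclusion holds for Lebesgue almost every Collet–Eckmann map with Julia set the sphere, hence on a set of positive measure in every degree. High iterates of these maps are matings of two polynomials, although all their critical orbits are dense. We also show that the answer to the question is negative in general.

## 1. Introduction

An *invariant Peano curve* of a rational map $F$ of degree $D\ge2$ is a continuous surjection $\gamma\colon S^1\to\widehat{\mathbb C}$ such that
$$F(\gamma(z))=\gamma(z^D)\qquad\text{for all } z\in S^1 .$$
Meyer [M1] constructed such a curve for all high iterates of a postcritically finite rational map with Julia set $\widehat{\mathbb C}$. In [M2] he deduced that these iterates are matings. In Sullivan's dictionary this corresponds to the virtual fibering of hyperbolic 3-manifolds and the sphere-filling curves of Cannon and Thurston [CT].

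Postcritically finite maps form a null set, whereas maps with Julia set $\widehat{\mathbb C}$ have positive measure by a theorem of Rees [Re]. This led Meyer to ask whether his theorem holds for them as well [M1, Open Problem 1].

Let $\mathrm{CE}_d$ be the set of rational maps $f$ of degree $d\ge 2$ for which there are $C>0$ and $\lambda>1$ such that
$$\|Df^j(v)\|\ge C\lambda^j\quad\text{for every critical value } v \text{ and all } j\ge0. \tag{1.1}$$
These are the *Collet–Eckmann maps* considered here. Their Julia set is the sphere, and they have positive Lebesgue measure in the space $\mathrm{Rat}_d$ of rational maps of degree $d$ [As]. Our main result reads as follows.

**Theorem 1.1.** *For Lebesgue almost every $f\in\mathrm{CE}_d$ and all sufficiently large $n$, the iterate $F=f^n$ has the following properties.*

1. *$F$ has an invariant Peano curve $\gamma$. It is Hölder continuous, its fibers have bounded cardinality, and it is obtained from the equator by a pseudo-isotopy of the sphere.*
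2. *$F$ is topologically conjugate to the mating of two polynomials whose Julia sets are dendrites.*

We recall the terms. A *pseudo-isotopy* is a homotopy starting at the identity that is an isotopy before its final time. If $P$ is a monic polynomial whose Julia set $J_P$ is a dendrite, let $\sigma_P(t)$ be the landing point of its external ray of angle $t$. The *mating* of two such polynomials $P,Q$ of equal degree is the map they induce on the quotient of $J_P\sqcup J_Q$ by the equivalence relation generated by $\sigma_P(t)\sim\sigma_Q(-t)$.

The theorem is proved for every map satisfying two explicit conditions on its critical orbits (Definition 2.3). These conditions force every critical orbit to be dense.

The closest earlier work is [M1] and [M2]. Before that, invariant Peano curves came from the quadratic matings of Rees, Shishikura and Tan Lei ([Ta], [Sh2]; see also [Mi1]) and from a criterion of Kameyama [Ka]. They have recently been studied as CaTherine wheels and zippers ([CL], [AHLZ]). All published constructions of invariant Peano curves for rational maps that we know of concern postcritically finite maps. Matings with infinite critical orbits are constructed in [YZ] and [AY], for example, but these have non-empty Fatou set.

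Some hypothesis beyond the Julia set being the sphere is needed.

**Theorem 1.2.** *If a rational map has an irrationally indifferent cycle, then none of its iterates has an invariant Peano curve. In every degree $d\ge2$ there are such maps whose Julia set is the sphere.*

### 1.1. Consequences

Both kinds of behavior occur arbitrarily close to the rational maps treated in [M1].

**Corollary 1.3.** *Let $f_0\in\mathrm{Rat}_d$ be postcritically finite with Julia set $\widehat{\mathbb C}$. Every neighborhood of $f_0$ contains a set of positive measure of maps satisfying the conclusions of Theorem 1.1. It also contains maps with Julia set $\widehat{\mathbb C}$ none of whose iterates has an invariant Peano curve.*

As in the postcritically finite case, the curve in Theorem 1.1 sends Lebesgue measure on the circle to the measure of maximal entropy (see Section 4).

### 1.2. Outline

Two ideas are taken from [M1]. The curve is approximated by lifting an initial isotopy repeatedly, and that isotopy comes from a spanning tree of tiles. In [M1] all isotopies fix the postcritical set. Here this set is dense, so no such isotopy can move anything.

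Instead, we lift by small perturbations of $F$ whose critical values move along with the curve. The difficulty is to make the perturbations tend to zero. For this we use *gates*, which are small disks that the curve visits essentially once. One gate persists throughout the construction. Pulling it back along the critical orbits gives ever smaller gates around the true critical values, and the perturbed critical values are steered into them. This is done in Sections 3 and 4, after the preparations in Section 2.

The initial isotopy is constructed in Section 5 and the polynomials in Section 6. Section 7 shows that almost every map in $\mathrm{CE}_d$ has the required critical orbits. Theorem 1.2 and Corollary 1.3 are proved in Section 8.

### 1.3. Notation

The distance $|z-z'|$, disks $B(z,r)$, segments, diameters and derivatives refer to the spherical metric. We identify $S^1$ with $\mathbb R/\mathbb Z$. We write $A\lesssim B$ if $A\le CB$ for a constant $C$. If $f^j(z)\in B$, the *pullback of $B$ to $z$* is the component of $f^{-j}(B)$ containing $z$. For a critical value $v$ of $f$ we put $v_j=f^j(v)$. Finally,
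$$\beta(z)=\operatorname{dist}(z,\operatorname{crit} f).$$

## 2. Collet–Eckmann maps

Let $f\in\mathrm{CE}_d$. By [GS] and [PRS], after decreasing $\lambda>1$, there is $\delta>0$ such that
$$\operatorname{diam}K\lesssim\lambda^{-j}\quad\text{if } K \text{ is connected and } \operatorname{diam}f^j(K)\le\delta. \tag{2.1}$$
Let $L\ge\max(2,\lambda)$ be a Lipschitz constant of $f$, and put $\alpha=\log\lambda/\log L$. In place of a visual metric we use
$$\varrho(z,z')=\sup_{i\ge0}\lambda^{-i}|f^i(z)-f^i(z')|.$$

**Lemma 2.1.** *We have $|z-z'|\le\varrho(z,z')\lesssim|z-z'|^\alpha$. If $K$ is connected and $\operatorname{diam}f^j(K)\le\delta$, then*
$$\operatorname{diam}_\varrho K\lesssim\lambda^{-j}\operatorname{diam}_\varrho f^j(K).$$

*Proof.* The first claim follows from $\min(\pi,L^ir)\le\pi^{1-\alpha}\lambda^ir^\alpha$.

If $K$ is not a point, there is by (2.1) a least $l>j$ with $\operatorname{diam}f^l(K)>\delta$. Then $\operatorname{diam}_\varrho f^j(K)\ge\delta\lambda^{j-l}$. On the other hand $\lambda^{-i}\operatorname{diam}f^i(K)\lesssim\lambda^{-l}$ for all $i$. This is trivial for $i\ge l$ and follows from (2.1) for $i<l$. ∎

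By the lemma we may decrease $\delta$ so that all pullbacks of disks of radius $\delta/2$ are uniformly small. They are then simply connected, and Koebe's theorem applies to them in the spherical metric.

The next lemma is essentially due to Przytycki and Rohde [PR].

**Lemma 2.2.** *For every $\varepsilon>0$ there is $\Delta$ with the following property. For all $z$ and $N$, and all but at most $\varepsilon N$ integers $j\in[1,N]$, the degree of $f^j$ on the pullback of $B(f^j(z),\delta/2)$ to $z$ is at most $\Delta$.*

*Proof.* Put $b_i=\log^+(1/\beta(f^i(z)))$. By [DPU, Lemma 2.3], $\sum_{i\le N}b_i\lesssim N$ once at most $2d-2$ terms are omitted. If the pullback of $B(f^j(z),\delta/2)$ to $f^i(z)$ contains a critical point, then $j-i\lesssim1+b_i$ by (2.1). So there are at most $CN$ such pairs $i<j\le N$. All but $\varepsilon N$ values of $j$ occur in at most $C/\varepsilon$ pairs, and we can take $\Delta=d^{C/\varepsilon}$. ∎

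**Definition 2.3.** A map $f\in\mathrm{CE}_d$ is *typical* if its critical points are simple and each critical value $v$ satisfies the following.

* **(T1)** $\beta(v_j)\ge\exp(-j^{1/1000})$ for all large $j$.
* **(T2)** For all large $n$, all $N\ge n^{100}$, all $p\in\widehat{\mathbb C}$ and all $b\in\mathbb Z$, there is $j\in[N,2N]$ with $j\equiv b \pmod n$ such that
$$|v_j-p|<n^{-2}\qquad\text{and}\qquad\beta(v_{j-i})\ge e^{-\sqrt i}\quad\text{for } n\le i\le j .$$

By (1.1), no $v_j$ is a critical point. So (T1) gives
$$\min_{j\le N}\beta(v_j)\ge\exp(-N^{1/1000})\quad\text{for all large } N. \tag{2.2}$$

Theorem 1.1 is the combination of the next two statements.

**Theorem 2.4.** *The conclusions of Theorem 1.1 hold for every typical map.*

**Theorem 2.5.** *Lebesgue almost every $f\in\mathrm{CE}_d$ is typical.*

## 3. The approximations $\gamma_\tau$

Through Section 6, $f$ is typical, $n$ is large, $F=f^n$ and $D=d^n$. In Sections 3 and 5 implicit constants do not depend on $n$. The letter $c$ denotes a critical point of $F$. Put
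$$N_k=n^{100k},\qquad\rho_0=e^{-\sqrt n/2},\qquad\rho_k=\lambda^{-N_k/2}\quad(k\ge1).$$

The critical values of $F$ are the points $v_b$ with $0\le b<n$, where $v$ is a critical value of $f$. There are fewer than $2dn$ of them. So we can fix a point $p$ such that $B(p,1/n)$ contains none.

### 3.1. Moving the critical values

Let $V(c,\rho)$ be the component of $F^{-1}(B(F(c),3\rho))$ containing $c$. By Lemma 2.1,
$$\operatorname{diam}f^i(V(c,\rho))\lesssim\rho^\alpha\qquad(0\le i\le n,\ \rho\le 3\rho_0). \tag{3.1}$$

**Lemma 3.1.** *The sets $V(c,\rho_0)$ are pairwise disjoint, and $F$ has degree two on each.*

*Proof.* Let $V=V(c,3\rho_0)$. If two of the sets $f^i(V)$, $0\le i<n$, contained critical points of $f$, then $\beta(v_j)\lesssim\rho_0^\alpha$ for some $v$ and some $j<n$. This contradicts (2.2). So $F$ has degree two on $V$. If $V(c',\rho_0)$ meets $V(c,\rho_0)$, then $c'\in V$, and hence $c'=c$. ∎

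A *marking* $x$ assigns a point $x(c)$ to each $c$, in such a way that
$$\|x\|:=\max_c|x(c)-F(c)|\le\rho_0 .$$
Critical points with the same image under $F$ may receive different points. In normal coordinates centered at $F(c)$, let
$$\psi_c(z)=z+\max\Big\{0,\,1-\frac{|z|}{2|x(c)|}\Big\}\,x(c),$$
with $\psi_c=\mathrm{id}$ if $x(c)=F(c)$. This is a homeomorphism. Define $F_x=\psi_c\circ F$ on $V(c,\rho_0)$, and $F_x=F$ elsewhere.

Then $F_x$ is a branched covering that depends continuously on $x$. It has the same critical points as $F$, and $F_x(c)=x(c)$. If $\|x\|\le\rho\le\rho_0$, then
$$|F_x-F|\le\rho\ \text{ everywhere},\qquad F_x=F\ \text{ outside }\bigcup_cV(c,\rho). \tag{3.2}$$

### 3.2. Lifts of isotopies

An *isotopy* of curves is a continuous family of embeddings $\gamma_\tau\colon S^1\to\widehat{\mathbb C}$. The open disk to the left of a Jordan curve is *white*, and the one to the right is *black*.

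We will construct an isotopy $\gamma_\tau$, a continuous path of markings $x_\tau$ with $x_\tau(c)\notin\gamma_\tau(S^1)$, and an orientation-preserving covering $m\colon S^1\to S^1$ of degree $D$, such that
$$F_{x_\tau}\circ\gamma_{\tau+1}=\gamma_\tau\circ m\qquad(\tau\ge0). \tag{3.3}$$
By counting preimages, $\gamma_{\tau+1}$ is then the full preimage of $\gamma_\tau$ under $F_{x_\tau}$. The same holds for the white and black disks. The color of the disk containing $x_\tau(c)$ does not depend on $\tau$. We call it the *color of $c$*.

**Lemma 3.2.** *Let $\gamma_\tau$ and $x_\tau$ be given for $j\le\tau\le j+1$, with $x_\tau(c)\notin\gamma_\tau(S^1)$. Suppose that (3.3) holds for $\tau=j$. Then the isotopy extends to $[j+1,j+2]$ so that (3.3) holds on $[j,j+1]$.*

*Proof.* The map $(z,\tau)\mapsto(F_{x_\tau}(z),\tau)$ is a covering over the complement of the graphs of the paths $x_\tau(c)$. Lift the homotopy $(t,\tau)\mapsto(\gamma_\tau(m(t)),\tau)$, starting from $\gamma_{j+1}$. If the lifts for $t$ and $t'$ agree at some time, then $m(t)=m(t')$, so they are lifts of the same path. They therefore agree at the start, and $t=t'$. ∎

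A path $\tau\mapsto\gamma_\tau(t)$ is called a *track*.

### 3.3. Gates

**Definition 3.3.** Let $U'\subset U$ be Jordan domains and $J\subset S^1$ a closed arc. The triple $(U',U,J)$ is a *gate* for a curve $\gamma$ if
$$\gamma^{-1}(U')\subset J\qquad\text{and}\qquad\gamma(J)\subset U .$$

If $\gamma$ is a Jordan curve with $\gamma(J)\subset U$, then exactly one white and one black component of $U\setminus\gamma(S^1)$ border $\gamma(J)$. The points of these two components are said to be *attached to $\gamma(J)$ in $U$*.

**Lemma 3.4.** *Let $\gamma_\tau$, $j\le\tau\le j+1$, be an isotopy with $\gamma_\tau(J)\subset U$. Let $y_j$ and $y_{j+1}$ be points of the same color that are attached in $U$ to $\gamma_j(J)$ and $\gamma_{j+1}(J)$, respectively. Then they are joined by a path $y_\tau\in U\setminus\gamma_\tau(S^1)$.*

*Proof.* By the isotopy extension theorem for surfaces, $\gamma_\tau$ extends to a continuous family of homeomorphisms $\Phi_\tau$ of the sphere. Take a short radial segment $[t,y]$, with $t\in J$ and $y$ on the given side of $S^1$, such that $\Phi_\tau([t,y])\subset U$ for all $\tau$. Then $\Phi_\tau(y)$ is attached to $\gamma_\tau(J)$ in $U$.

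Join $y_j$ to $\Phi_j(y)$ by a path in $U\setminus\gamma_j(S^1)$. Its image under $\Phi_\tau\Phi_j^{-1}$ stays in $U$ for $\tau$ near $j$. Traverse it during this time, then follow $\Phi_\tau(y)$, and treat the other end in the same way. ∎

The construction starts from the following data, whose existence is proved in Section 5.

**Proposition 3.5** (Initial isotopy). *There are a covering $m$, an isotopy $\gamma_\tau$ $(0\le\tau\le2)$ and markings $x_\tau$ $(0\le\tau\le1)$ as in (3.3), with $D-1$ critical points of each color. Furthermore there are triples $(B_i',B_i,I_i)$, $0\le i\le\nu$, such that the following hold.*

* **(I1)** *$B(p,2n^{-2})\subset B_0'\subset B_0\subset B(p,3n^{-2})$. The domains $B_1,\dots,B_\nu$ are disjoint and have diameter at most $\rho_0$. Each critical value $u$ of $F$ satisfies $B(u,\lambda^{-n})\subset B_i'$ for some $i\ge1$.*
* **(I2)** *Each triple is a gate for every curve at uniform distance at most $\lambda^{-n/3}$ from $\gamma_1$.*
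* **(I3)** *If $F(c)\in B_i$, then $x_1(c)$ is attached to $\gamma_1(I_i)$ in $B_i$.*
* **(I4)** *Each track has $\varrho$-diameter at most $\lambda^{-n/2}$ over the time interval $[1,2]$.*

For a critical value $u\in B_i$ of $F$, put $(U_0'(u),U_0(u),J_0(u))=(B_i',B_i,I_i)$. Smaller gates at $u$ will be pullbacks of the gate at $p$.

**Lemma 3.6.** *For each critical value $u$ of $F$ and each $k\ge1$ there are an integer $l=l_k(u)\in[N_k/(2n),N_k]$ and a univalent branch $g$ of $F^{-l}$ on $B_0$ such that $U_k(u)=g(B_0)$ and $U_k'(u)=g(B_0')$ satisfy:*

1. *$u\in U_k'(u)\subset U_k(u)\subset U_{k-1}'(u)$, and $\operatorname{diam}U_k(u)\le\rho_k$;*
2. *for $0\le i<l$, the set $F^i(U_k(u))$ is disjoint from every $V(c,\rho_{k-1})$.*

*Proof.* Write $u=v_b$ with $0\le b<n$. Take $j$ from (T2) with $N=N_k$, and put $l=(j-b)/n$.

For $1\le i\le j$, the pullback of $B(p,1/n)$ to $v_{j-i}$ contains no critical point of $f$. For $i\le n$ this follows from the choice of $p$. For $i>n$ the pullback has diameter at most $C\lambda^{-i}<e^{-\sqrt i}\le\beta(v_{j-i})$. So all these pullbacks are univalent, which defines $g$.

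By (2.1), $\operatorname{diam}U_k(u)\le C\lambda^{n-N_k}<\rho_k$. Since $B(v_j,n^{-2})\subset B_0'$, the set $U_k'(u)$ contains $B(u,n^{-2}L^{-2N_k})\supset B(u,\rho_{k+1})$. Together with (I1), this gives (1).

By Koebe's theorem, the pullback of $B_0$ to $v_{j-i}$ has diameter $\lesssim\beta(v_{j-i})/n$ for $i\geq 1$. So by (2.2) its distance from $\operatorname{crit}f$ is at least $\frac12\exp(-(2N_k)^{1/1000})$. On the other hand, by (3.1), each point of $V(c,\rho_{k-1})$ comes within $C\rho_{k-1}^\alpha$ of $\operatorname{crit}f$ in fewer than $n$ steps. For large $n$ the second number is smaller than the first, for all $k\ge1$. This gives (2). ∎

### 3.4. The induction

Put $T_0=1$ and $T_{k+1}=T_k+N_{k+1}$.

**Proposition 3.7.** *The families $\gamma_\tau$ and $x_\tau$ extend to all $\tau\ge0$ so that (3.3) holds and $\gamma_\tau$ converges uniformly. There are arcs $J_k(u)$ such that for all $\tau\ge T_k$ we have $\|x_\tau\|\le\rho_k$, and $(U_k'(u),U_k(u),J_k(u))$ is a gate for $\gamma_\tau$. For $k\ge1$, the map $m^{l_k(u)}$ is injective on $J_k(u)$.*

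*Proof.* Let $j$ be an integer with $T_k\le j<T_{k+1}$. Assume that $x_\tau$ is defined for $\tau\le j$ and $\gamma_\tau$ for $\tau\le j+1$, and that:

* (A) $\|x_\tau\|\le\rho_h$ whenever $T_h\le\tau\le j$;
* (B) $x_j(c)$ is attached to $\gamma_j(J_k(u))$ in $U_k(u)$, where $u=F(c)$.

For $j=1$ this holds by Proposition 3.5.

*Step 1: the curves stay close to $\gamma_1$.* Let $e_i$ be the largest $\varrho$-diameter of a track over $[i,i+1]$. Let $1\le i<j$ and $T_h\le i<T_{h+1}$. By (3.2), (3.3) and (A), $F$ maps each track over $[i+1,i+2]$ into the closed $\rho_h$-neighborhood of a track over $[i,i+1]$. Starting from $e_1\le\lambda^{-n/2}$, Lemma 2.1 gives successively
$$e_{i+1}\le C\lambda^{-n}(e_i+\rho_h^\alpha).$$
For large $n$ we have $\sum_{h\ge0}N_{h+1}\rho_h^\alpha\le1$. Summing the inequalities yields
$$e_1+\dots+e_j\le\lambda^{-n/3}. \tag{3.4}$$
By (I2), all triples $(B_i',B_i,I_i)$ are gates for $\gamma_\tau$ when $1\le\tau\le j+1$.

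*Step 2: the gate at $p$ pulls back.* Let $h\ge1$ and $T_h\le\tau\le j+1$. Let $l=l_h(u)$ and $g$ be as in Lemma 3.6. Then $\tau-l\ge T_{h-1}$. The map
$$G=F_{x_{\tau-l}}\circ\dots\circ F_{x_{\tau-1}}$$
satisfies $G\circ\gamma_\tau=\gamma_{\tau-l}\circ m^l$, and $\gamma_\tau$ is the full preimage of $\gamma_{\tau-l}$ under $G$. By (A), (3.2) and Lemma 3.6(2), $G=F^l$ on $U_h(u)$.

Hence $\gamma_\tau^{-1}\circ g\circ\gamma_{\tau-l}$ is a branch of $m^{-l}$ on $I_0$. It is continuous in $\tau$, and therefore independent of $\tau$. Call its image $J_h(u)$. Then $\gamma_\tau(J_h(u))\subset U_h(u)$.

If $\gamma_\tau(t)\in U_h'(u)$, then $\gamma_{\tau-l}(m^l(t))\in B_0'$, so $m^l(t)\in I_0$. Since $\gamma_\tau(t)=g(\gamma_{\tau-l}(m^l(t)))$, we get $t\in J_h(u)$. Thus $(U_h'(u),U_h(u),J_h(u))$ is a gate for $\gamma_\tau$. From $U_h(u)\subset U'_{h-1}(u)$ we also get $J_h(u)\subset J_{h-1}(u)$.

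*Step 3: the next time interval.* For each $c$, with $u=F(c)$, choose a point $x_{j+1}(c)$ of the color of $c$ that is attached to $\gamma_{j+1}(J_k(u))$ in $U_k(u)$. If $j+1=T_{k+1}$, choose it attached to $\gamma_{j+1}(J_{k+1}(u))$ in $U_{k+1}(u)$. By Step 2 this is possible and is a stronger condition.

Lemma 3.4 joins $x_j(c)$ to $x_{j+1}(c)$ within $U_k(u)$. Lemma 3.2 then extends the isotopy to $[j+1,j+2]$. Now (A) and (B) hold for $j+1$.

This completes the induction. Uniform convergence follows from (3.4). ∎

## 4. Construction of $\gamma$

In this section and in Section 6, constants may depend on $n$.

**Proposition 4.1.** *$F$ has a Hölder continuous invariant Peano curve $\gamma$ with the following properties.*

* **($\gamma$1)** *For each $t$, the $D$ points $\gamma(s)$ with $Ds=t$ are the preimages of $\gamma(t)$ under $F$, listed with multiplicity.*
* **($\gamma$2)** *Each critical value of $F$ has exactly one preimage under $\gamma$.*
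* **($\gamma$3)** *There are Jordan curves $\gamma^j$, branched coverings $F_j=F_{x_j}$ and circle coverings $m_j$ with $F_j\circ\gamma^{j+1}=\gamma^j\circ m_j$. They converge uniformly to $\gamma$, $F$ and $t\mapsto Dt$, respectively. The point $F_j(c)$ lies on the side of $\gamma^j$ given by the color of $c$.*

*Proof.* Let $\gamma_\infty=\lim\gamma_\tau$. Then $F\circ\gamma_\infty=\gamma_\infty\circ m$. Cut the loop $\gamma_\infty$ into finitely many pieces of diameter at most $\delta$. By (2.1),
$$\text{every lift by } F^j \text{ of a subpath of this loop has diameter}\lesssim\lambda^{-nj}. \tag{4.1}$$

Let $\tilde m$ be a lift of $m$ to $\mathbb R$. The uniform limit of $D^{-j}\tilde m^j$ induces a monotone map $\phi\colon S^1\to S^1$ of degree one with $\phi\circ m=D\phi$. All iterates of $m$ are injective on each fiber of $\phi$. So by (4.1), $\gamma_\infty$ is constant on these fibers. Hence $\gamma_\infty=\gamma\circ\phi$ for a continuous $\gamma$ with $F(\gamma(t))=\gamma(Dt)$. By (4.1), $\gamma$ maps arcs of length $D^{-j}$ to sets of diameter $\lesssim\lambda^{-nj}$, so it is Hölder continuous.

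Choose orientation-preserving homeomorphisms $\phi_j\to\phi$. Then ($\gamma$3) holds with $\gamma^j=\gamma_j\circ\phi_j^{-1}$ and $m_j=\phi_j\circ m\circ\phi_{j+1}^{-1}$.

The curve $\gamma^{j+1}$ maps $m_j^{-1}(t)$ bijectively onto $F_j^{-1}(\gamma^j(t))$. In the limit this gives ($\gamma$1). So the image of $\gamma$ is closed and backward invariant. Since the Julia set is the sphere, $\gamma$ is onto.

Finally, let $u$ be a critical value of $F$. By Proposition 3.7, $\gamma_\infty^{-1}(u)\subset J_k(u)$ for all $k$. The arc $\phi(J_k(u))$ has length at most $D^{-l_k(u)}$, which tends to $0$. This gives ($\gamma$2). ∎

Property ($\gamma$1) passes to the iterates of $F$. By the equidistribution of preimages [Ly], $\gamma$ therefore sends Lebesgue measure to the measure of maximal entropy.

**Lemma 4.2.** *The fibers of $\gamma$ have bounded cardinality.*

*Proof.* Apply Lemma 2.2 with $\varepsilon=1/(2n)$. We obtain $\Delta$ such that for every $z$ there are infinitely many $j$ for which
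$$F^j \text{ has degree at most }\Delta\text{ on the pullback of } B(F^j(z),\delta/2)\text{ to } z. \tag{4.2}$$
Choose $a\in(0,1)$ such that $\gamma$ maps arcs of length $a$ to sets of diameter less than $\delta/2$.

Let $t_1,\dots,t_M$ be distinct points of $\gamma^{-1}(z)$. For large $j$ as in (4.2), the arcs $[t_i,t_i+aD^{-j}]$ are disjoint, and $\gamma$ maps them into the pullback. By ($\gamma$1), the map $t\mapsto D^jt$ is at most $\Delta$-to-one on their union. Hence $Ma\le\Delta$. ∎

## 5. Construction of the initial isotopy

We now prove Proposition 3.5. A quantity is called *negligible* if it is at most $\lambda^{-n}e^{O(\sqrt n)}$.

### 5.1. Putting the critical values near an equator

Let $r=e^{-\sqrt n}$. Start with the disks of radius $r$ around the critical values of $F$. Whenever two disks are less than $2r$ apart, replace them by a smallest disk containing both. This does not increase the sum of the numbers $(\text{radius}+r)$.

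We end with disks $B(z_i,R_i)$, $1\le i\le\nu<2dn$, such that the disks $B(z_i,R_i+r)$ are disjoint and have diameter at most $8dnr\le\rho_0$. Add $z_0=p$ and $R_0=2n^{-2}$. Disjointness is preserved.

Let $h_1$ be the homeomorphism that is radial and piecewise linear in each $B(z_i,R_i+r)$, maps $B(z_i,R_i)$ onto $B(z_i,r^{20})$, and is the identity elsewhere.

Choose an axis of the sphere such that the $z_i$ are at distance at least $1/n$ from the poles and their longitudes differ by at least $rn^{-3}$. The $z_i$ are $r$-separated, so a random axis fails with probability $O(1/n)$. Interpolate the latitudes of the $z_i$ linearly as a function of longitude. Let $h_2$ move this graph to the equator, piecewise linearly on each meridian. It is $r^{-2}$-bi-Lipschitz for large $n$.

For the rest of this section, lengths, distances and segments refer to the pullback of the spherical metric by $h_2\circ h_1$. This metric is again round, and it is $e^{O(\sqrt n)}$-bi-Lipschitz to the original one. Its equator $\mathcal C$ passes through all $z_i$. Let $X_w$ and $X_b$ be the two closed hemispheres.

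Put $r_*=r^{10}$, and let $B_i(a)$ be the open disk of radius $ar_*$ around $z_i$ in the new metric. In terms of the original disks,
$$B(z_i,R_i)\subset B_i(1)\subset B_i(10)\subset B(z_i,R_i+r).$$
Thus (I1) holds with $B_i'=B_i(2)$ and $B_i=B_i(8)$.

We only use markings with $x(c)\in B_i(5)$ whenever $F(c)\in B_i(1)$. Call a path *short* if all its lifts by all such $F_x$ have negligible $\varrho$-diameter. Subpaths of short paths are short, and so are concatenations of $O(n)$ short paths. By (3.2) and Lemma 2.1, paths of bounded length and paths inside one $B_i(10)$ are short. Lifting paths gives the following.

**(S)** Let $R$ be a simply connected domain containing no point $x(c)$. If any two points of $R$ are joined in $R$ by a short path, then the components of $F_x^{-1}(R)$ have negligible $\varrho$-diameter.

Let $R_w$ and $R_b$ be the open $r_*$-neighborhoods of $X_w$ and $X_b$ with all disks $\overline{B_i(5)}$ removed. These domains are simply connected, and any two points in one of them are joined in it by a path of bounded length. By (S), *every* path in $R_w$ or in $R_b$ is short.

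### 5.2. The spanning tree

Define the marking $x_*$ by $x_*(c)=z_i$ if $F(c)\in B_i(1)$. All critical values of $F_{x_*}$ lie on $\mathcal C$. So $F_{x_*}^{-1}(\mathcal C)$ cuts the sphere into $D$ white and $D$ black closed *tiles*, which are mapped homeomorphically onto $X_w$ and $X_b$. By (S) their diameters are negligible, and in particular much smaller than $r_*$.

White tiles meet only at critical points, two at each. Let $\mathcal G$ be the graph whose vertices are the white tiles and whose edges are the $2D-2$ critical points.

For a connected set $A$, let $\mathcal G(A)$ be the subgraph spanned by the white tiles that meet some tile meeting $A$. This subgraph is connected. Indeed, the boundaries of the tiles meeting $A$ form a connected set, which is covered by the tiles of $\mathcal G(A)$ and met by each of them.

Consider the connected sets
$$Z=\widehat{\mathbb C}\setminus\bigcup_iB_i(6),\qquad Z^+=\{z\in Z\cap X_w:\operatorname{dist}(z,\mathcal C)\ge r_*/2\}.$$
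The graphs $\mathcal G(Z)$ and $\mathcal G_i=\mathcal G(\overline{B_i(3)})$ are pairwise disjoint.

Let $S_i\subset X_w$ be the segment of the meridian through $z_i$ between $\partial B_i(3)$ and $\partial B_i(6)$. Let $\pi_i$ be a shortest path in $\mathcal G(S_i)$ from $\mathcal G_i$ to $\mathcal G(Z)$. It ends in $\mathcal G(Z^+)$, because $Z$ and $Z^+$ agree near $S_i$.

Choose a spanning tree of $\mathcal G(Z^+)$ and extend it to one of $\mathcal G(Z)$. Add the paths $\pi_i$ and a spanning tree of each $\mathcal G_i$. Extend the resulting tree to a spanning tree $\mathcal T$ of $\mathcal G$. Color the $D-1$ edges of $\mathcal T$ white and the other $D-1$ critical points black.

Obtain $x_0$ from $x_*$ by pushing $x_*(c)$ very slightly into the open hemisphere of the color of $c$. This joins the two white tiles at each white critical point and separates them at each black one. Put
$$\Omega=F_{x_0}^{-1}(\operatorname{int}X_w).$$
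Small crosscuts through the white critical points divide $\Omega$ into $D$ disks, which we call *pieces*. Each piece lies in an arbitrarily small neighborhood of its white tile, and the pieces are glued according to $\mathcal T$. Hence $\Omega$ is a Jordan domain, and $F_{x_0}\colon\partial\Omega\to\mathcal C$ is a covering of degree $D$.

The crosscut at the last edge of $\pi_i$ cuts off a Jordan domain $\Omega_i\subset\Omega$. It contains the pieces of $\mathcal G_i$ and none of the pieces of $\mathcal G(Z)$. So the arc $A_i=\partial\Omega\cap\overline{\Omega_i}$ satisfies
$$\partial\Omega\cap\overline{B_i(3)}\subset A_i\subset\overline{\Omega_i}\subset B_i(7). \tag{5.1}$$

**Lemma 5.1.** *Any two points of $\Omega$ are joined in $\Omega$ by a short path.*

*Proof.* Fix a base point in a piece of $\mathcal G(Z^+)$, and join a given point to it through the pieces prescribed by $\mathcal T$. The tree $\mathcal T$ meets both $\mathcal G(Z)$ and $\mathcal G(Z^+)$ in subtrees. So the path has at most three parts.

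The first uses pieces outside $\mathcal G(Z)$ and lies in one $B_i(7)$. The second uses pieces of $\mathcal G(Z)\setminus\mathcal G(Z^+)$ and lies in $R_b$. The third uses pieces of $\mathcal G(Z^+)$ and lies in $R_w$. Each part is short. ∎

### 5.3. Deforming $\mathcal C$ to $\partial\Omega$

The pieces of $\mathcal G(Z^+)$ and of the paths $\pi_i$ lie in $\Omega\cap\operatorname{int}X_w$. From the base point, travel through $\mathcal G(Z^+)$ and then through $\pi_i$ until $\overline{B_i(4)}$ is first reached, at a point $q_i\in\Omega_i$. The points $q_i$ are thus accessible from a single component of $(\Omega\cap\operatorname{int}X_w)\setminus\bigcup_i\overline{B_i(4)}$. Thickening a tree that joins them there, we get a Jordan domain $Y$ with
$$\overline Y\subset\Omega\cap\operatorname{int}X_w,\qquad\overline Y\cap\overline{B_i(4)}=\{q_i\}.$$

Let $a_i$ be the segment from $q_i$ to $z_i$. Let $a_i'$ be the segment from $q_i$ to a nearest point of $\partial\Omega\cap\overline{B_i(4)}$. Both lie in $\overline{B_i(4)}$. They cross the closed annuli $X_w\setminus Y$ and $\overline\Omega\setminus Y$, respectively.

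Prolong both beyond $q_i$ by a small arc in $Y\cap\Omega_i\cap B_i(5)$, ending at a point $y_i$. We call the prolonged arcs *slits*. Also choose points $y_i'\in B_i(3)\setminus\overline\Omega$.

Let $\gamma_0$ parametrize $\mathcal C$ as the positively oriented boundary of $X_w$. Define $\gamma_\tau$ and $x_\tau$ for $0\le\tau\le1$ in four consecutive moves.

1. The curve rests, and the white points $x(c)$ move in $B_i(5)\cap\operatorname{int}X_w$ to $y_i$.
2. The marking rests, and the curve sweeps out $X_w\setminus Y$ from $\mathcal C$ to $\partial Y$.
3. The curve rests, and the black points $x(c)$ move in $B_i(4)$ to $y_i'$.
4. The marking rests, and the curve sweeps out $\overline\Omega\setminus Y$ from $\partial Y$ to $\partial\Omega$.

Here "sweeps out" means that $(t,\tau)\mapsto\gamma_\tau(t)$ is a homeomorphism onto the annulus. By the Schönflies theorem we can arrange that the segments $a_i$ in move 2, and the segments $a_i'$ in move 4, are tracks.

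The curve never meets the marked points. Put $m=\gamma_0^{-1}\circ F_{x_0}\circ\gamma_1$, and extend the isotopy to $[1,2]$ by Lemma 3.2.

Let $I_i=\gamma_1^{-1}(A_i)$. A displacement by $\lambda^{-n/3}$ in the original metric is smaller than $r_*$ in the new one. So (I2) follows from (5.1).

The point $y_i$ lies in $\Omega_i$. The point $y_i'$ is joined to $A_i$ by a segment in $B_i(3)$ that otherwise avoids $\overline\Omega$. This gives (I3).

For (I4), it suffices to show that the lifted tracks have negligible $\varrho$-diameter during each move. In moves 1 and 3, (3.2) shows that $F$ maps a lifted track into a closed spherical disk of radius $\rho_0$. So Lemma 2.1 applies.

In move 2 let $R$ be $\operatorname{int}X_w$ minus its slits, and in move 4 let $R$ be $\Omega$ minus its slits. In both cases $R$ is simply connected and contains no marked point. Two points of $R$ are joined in the unslit domain by a short path, namely a segment or a path from Lemma 5.1. Whenever this path meets a slit, replace the part up to its last visit to that slit by a detour around the slit inside $B_i(5)$. The result lies in $R$ and consists of $O(n)$ short paths. So (S) applies to $R$.

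Every track other than the segments $a_i$ or $a_i'$ lies in $R$, except for one endpoint. Its lifts therefore have negligible $\varrho$-diameter. The same follows for the remaining tracks by continuity. This proves (I4) and Proposition 3.5. ∎

## 6. Unmating $F$

We return to the spherical metric and to the curve $\gamma$ of Proposition 4.1. As in [M2], we split the relation $\gamma(s)=\gamma(t)$ into a white and a black part.

### 6.1. Two laminations

Let $F^i(z)=c$ be a critical point. No other point of the orbit of $z$ is critical. By ($\gamma$1) and ($\gamma$2), the fiber $\gamma^{-1}(z)$ consists of exactly two points, and they differ by a multiple of $D^{-i-1}$. We call this fiber a *chord of depth $i$* and give it the color of $c$. There are $(D-1)D^i$ white chords of depth $i$.

Write $s\sim_wt$ if no white chord separates $s$ from $t$ in $S^1$. Define $\sim_b$ in the same way.

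Let $\omega_j(s,t)$ be the infimum of the diameters of paths from $\gamma^j(s)$ to $\gamma^j(t)$ in the closed white disk of $\gamma^j$. The $\omega_j$ are equicontinuous pseudometrics on $S^1$. Mapping paths forward by $F_j$ and lifting them by $F_j$, we obtain from ($\gamma$3)
$$\begin{aligned}\omega_j(s,t)\to0&\implies\omega_j(Ds,Dt)\to0,\\ \omega_j(Ds,t')\to0&\implies\min_{t:\,Dt=t'}\omega_j(s,t)\to0.\end{aligned} \tag{6.1}$$

**Lemma 6.1.** *The conditions $s\sim_wt$, $\lim\omega_j(s,t)=0$ and $\liminf\omega_j(s,t)=0$ are equivalent. The same holds for the other color.*

*Proof.* We first show that $\omega_j(s,t)\to0$ for each white chord $\{s,t\}$.

Suppose the chord is $\gamma^{-1}(c)$. A shortest segment from $F_j(c)$ to $\gamma^j$ lies in the closed white disk, and its length tends to $0$. Its two lifts starting at $c$ form a small white path between points $\gamma^{j+1}(s_j)$ and $\gamma^{j+1}(t_j)$. Here $s_j\ne t_j$ and $m_j(s_j)=m_j(t_j)$. So $s_j$ and $t_j$ stay apart, and they accumulate only on $\{s,t\}$. This proves the claim for depth $0$. It follows for all depths by induction, using (6.1) and ($\gamma$1).

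Now let $\liminf\omega_j(s,t)=0$, and suppose that a white chord $\{s',t'\}$ separates $s$ from $t$. The two corresponding paths in the closed white disk must meet. Hence $\gamma(s)=\gamma(s')$, which is impossible because the chord is a whole fiber. So $s\sim_wt$. In particular, white chords do not cross each other.

Conversely, let $s\sim_wt$. The $D^i-1$ white chords of depth less than $i$ cut the unit disk into $D^i$ regions. Each region meets $S^1$ in arcs whose total length is a positive multiple of $D^{-i}$, and therefore exactly $D^{-i}$.

On the arcs of one region, $\gamma$ forms a closed path. This path is a lift by $F^i$ of the loop $\gamma$ traversed once, so its diameter is $\lesssim\lambda^{-ni}$ by (4.1). The points $s,t$ lie in the closure of one region. Following its arcs and using the claim for its chords gives $\limsup_j\omega_j(s,t)\lesssim\lambda^{-ni}$. Now let $i\to\infty$. ∎

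Thus $\sim_w$ and $\sim_b$ are equivalence relations whose classes lie in fibers of $\gamma$.

**Lemma 6.2.** *The relations $\sim_w$ and $\sim_b$ generate the equivalence relation $\gamma(s)=\gamma(t)$.*

*Proof.* Split a fiber into non-empty sets $A$ and $A'$. They are finite by Lemma 4.2. Let $s\in A$ and $t\in A'$.

The segment from $\gamma^j(s)$ to $\gamma^j(t)$ shrinks to a point. So it meets $\gamma^j$ only at parameters that approach $A\cup A'$. For large $j$, some subsegment has one endpoint with parameter near $A$, the other with parameter near $A'$, and no interior point on $\gamma^j$. This subsegment lies in the closed white or the closed black disk. By Lemma 6.1, some point of $A$ is related to some point of $A'$ by $\sim_w$ or $\sim_b$. ∎

### 6.2. The polynomials

We use the following theorem of Kiwi [Ki, Theorem 1]. Let $\sim$ be a closed equivalence relation on $S^1$ whose classes are finite and pairwise unlinked. Assume that:

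* for each class $A$, the set $DA$ is a class;
* for each component $(s,t)$ of $S^1\setminus A$, the arc $(Ds,Dt)$ is a component of $S^1\setminus DA$;
* $S^1/\!\sim$ contains no periodic simple closed curve whose return map is a homeomorphism.

Then there is a monic polynomial of degree $D$ with connected Julia set such that $\sim$ is generated by the pairs of angles whose prime end impressions intersect.

The relation $\sim_w$ satisfies these assumptions. It is closed by its definition. Its classes are finite by Lemma 4.2. They are unlinked by Lemma 6.1, since paths in a closed disk with linked endpoints meet. Classes are mapped onto classes by (6.1).

A class is either a white chord of depth $0$, whose image is a point, or it lies on the open arcs of one of the $D$ regions cut out by these chords. There $t\mapsto Dt$ is injective and preserves cyclic order. Finally, any two points of $S^1/\!\sim_w$ are separated by a third, namely a white chord. So the quotient contains no simple closed curve.

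Let $P$ be the resulting polynomial. Kiwi's theorem does not give local connectivity, so we prove it.

**Lemma 6.3.** *$J_P$ is a dendrite, and $\sigma_P(s)=\sigma_P(t)$ if and only if $s\sim_wt$.*

*Proof.* Define $\pi\colon\mathbb C\to S^1/\!\sim_w$ by sending the ray of angle $t$ and its impression to the class of $t$.

The rays and impressions of a white chord form a closed connected set. It separates the rays and impressions on one side of the chord from those on the other, and it misses every bounded Fatou component. So $\pi$ is constant on the boundary of such a component, and we extend it by this constant.

Then $\pi$ is continuous and semi-conjugates $P$ to the map induced by $t\mapsto Dt$. For a class $A$, the part $K_A$ of $\pi^{-1}(A)$ in the filled Julia set is a full continuum. The map $\Pi=\gamma\circ\pi$ is well defined and satisfies $\Pi\circ P=F\circ\Pi$.

*Claim: $\Pi$ maps critical points of $P$ to critical points of $F$.* Let $A$ be a white chord of depth $0$. Then $K_A$ is a component of $P^{-1}(K_{DA})$. The two rays with angles in $A$ accumulate only on $K_A$ and have the same image. So $P$ is not injective on any neighborhood of $K_A$. Since $K_{DA}$ is full, $K_A$ contains a critical point. The $D-1$ such chords account for all critical points of $P$, which proves the claim.

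It remains to show that every $K=K_A$ is a point. Let $z=\Pi(K)$. Take a sequence of times $j$ as in (4.2) along which $\pi(P^j(K))$ converges to a class $A'$. Choose Jordan domains $K_{A'}\subset O'\Subset O$ with $\operatorname{diam}\Pi(O)<\delta/2$. For large $j$ in the sequence, $P^j(K)\subset O'$. Let $O_j$ be the component of $P^{-j}(O)$ containing $K$.

For $i<j$, the set $\Pi(P^i(O_j))$ lies in the pullback of $B(F^j(z),\delta/2)$ to $F^i(z)$. By the claim and (4.2), at most $\log_2\Delta$ of the sets $P^i(O_j)$ contain a critical point. So $P^j\colon O_j\to O$ has bounded degree, and the modulus of $O_j\setminus K$ is bounded below.

If $K$ were not a point, all $O_j$ would contain a fixed neighborhood of $K$. This neighborhood contains escaping points, contradicting $P^j(O_j)=O$.

Hence all impressions are points and there are no bounded Fatou components. The lemma follows from Carathéodory's theorem. ∎

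*Proof of Theorem 2.4.* The same argument gives a polynomial $Q$ with $\sigma_Q(-s)=\sigma_Q(-t)$ if and only if $s\sim_bt$. The mating of $P$ and $Q$ is the quotient of $t\mapsto Dt$ by the relation generated by $\sim_w$ and $\sim_b$. By Lemma 6.2, $\gamma$ induces a conjugacy from this quotient to $F$.

For the pseudo-isotopy, glue the planes of $P$ and $Q$ along their circles at infinity. The two maps $\Pi$ extend $\gamma$ to a surjection between spheres, whose fibers are connected by Lemma 6.2. The fibers do not separate the sphere, since points do not separate the image.

By Moore's theorem [Da, Theorems 13.4 and 25.1], this extension is the end of a pseudo-isotopy followed by a homeomorphism. After precomposing with the reflection in the equator if necessary, the homeomorphism preserves orientation. It is then isotopic to the identity and can be absorbed into the pseudo-isotopy. The remaining assertions are Proposition 4.1 and Lemma 4.2. ∎

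## 7. Almost every Collet–Eckmann map is typical

We prove Theorem 2.5 by comparing stretches of a critical orbit with random orbits of a fixed map. Typical critical orbits of real quadratic maps were studied by Avila and Moreira [AM]. Related comparisons of phase and parameter space for rational maps appear in [AGMV] and [JX].

Let $f\in\mathrm{CE}_d$ have simple critical points. By [PRL, Theorems B and C], it has an absolutely continuous invariant probability measure $\mu$ whose density is bounded below. Moreover, for some $\theta<1$,
$$\Big|\int(\varphi\circ f^j)\,\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\lesssim\theta^j\|\varphi\|_\infty\|\psi\|_{\mathrm{Lip}}. \tag{7.1}$$
By [RS, Main Theorem] the density is in $L^q$ for all $q<2$. Thus
$$\operatorname{area}\lesssim\mu,\qquad\mu(B(z,r))\lesssim r^{1/2}. \tag{7.2}$$

### 7.1. Transversality

The maps with a multiple critical point or a finite critical orbit lie in countably many proper subvarieties. We discard them.

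Let $f_a$ be a holomorphic family through $f$. Its tangent vector $\dot f$ is a holomorphic section of $f^*T\widehat{\mathbb C}$. Follow a critical value $v=f(c)$ holomorphically, and put $\xi_j(a)=f_a^j(v(a))$. At the parameter of $f$, the chain rule gives
$$Df^j(v)^{-1}\xi_j'\longrightarrow\Lambda(\dot f):=\dot f(c)+\sum_{i\ge0}Df^{i+1}(v)^{-1}\dot f(v_i).$$
The next lemma is a case of Levin's transversality theorem [Le]. We include the standard argument.

**Lemma 7.1.** *The linear form $\Lambda$ is not zero.*

*Proof.* For continuous vector fields $X$, put $\ell(X)=\sum_{i\ge0}Df^i(v)^{-1}X(v_i)$. The $v_i$ are distinct, so $\ell\ne0$.

Given a smooth vector field $Y$, choose $\dot f$ equal to $Y\circ f$ at the $2d-2$ critical points. This is possible because $f^*T\widehat{\mathbb C}$ has degree $2d$. Then
$$X=Y-(Df)^{-1}(Y\circ f-\dot f)$$
is Lipschitz, and $\bar\partial X=\bar\partial Y-f^*\bar\partial Y$. By telescoping, $\ell(X)=\Lambda(\dot f)$.

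Suppose $\Lambda=0$. Taking $Y=0$ shows that $\ell$ vanishes on holomorphic fields. So $\ell(X)=\int q\,\bar\partial X$ for an integrable quadratic differential $q\ne0$, the Cauchy transform of $\ell$. Every smooth Beltrami differential is of the form $\bar\partial Y$, so $f_*q=q$.

There is then no cancellation in the push-forward, and $\bar q/|q|$ is an invariant line field. Almost every point is conical [PRL, Theorem A], so $f$ is a Lattès map [Ha]. This contradicts the fact that the orbit of $v$ is infinite. ∎

Work in local coordinates on $\mathrm{Rat}_d$, with one critical value $v$. The maps for which $v$ violates (T1) or (T2) form a Borel set. By Lemma 7.1 and Fubini's theorem, it suffices to treat a family $f_a$ with $a$ in a disk, and those parameters where $f_a\in\mathrm{CE}_d$ and $\Lambda(\partial_af_a)\ne0$.

These parameters are covered by countably many relatively compact sets $E$ with the following two properties. The constants in (1.1), (2.1), Lemmas 2.1 and 2.2, (7.1) and (7.2) are uniform on $E$. Also, uniformly on $E$,
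$$\|\xi_j'(a)\|\gtrsim\|Df_a^j(v(a))\|\quad\text{for large } j. \tag{7.3}$$
Fix such a set $E$. Constants may now depend on $E$. We take $L$ to be a Lipschitz constant for $f_a(z)$ in both variables.

### 7.2. From parameters to points

**Lemma 7.2.** *There are $\varepsilon\in(0,1/3)$ and $\kappa>0$ such that the following holds for all large $N$. Let $a_0\in E$, let $f=f_{a_0}$, and let $\mu$ be its invariant measure. There are a disk $\mathbb D_0$ centered at $a_0$, of radius at most $e^{-\varepsilon N}$, and a holomorphic map $y\colon\mathbb D_0\to\widehat{\mathbb C}$ such that:*

1. *$|\xi_{N+i}(a)-f^i(y(a))|\le e^{-\varepsilon N}$ for $a\in\mathbb D_0$ and $0\le i\le\varepsilon N$;*
2. *$\operatorname{area}(y^{-1}(S))\lesssim\mu(S)^\kappa\operatorname{area}(\mathbb D_0)$ for every Borel set $S$.*

*Proof.* Choose $\varepsilon$ with $L^{2\varepsilon}e^{\varepsilon}<\lambda^{1-\varepsilon}$. By Lemma 2.2 there is $j\in[(1-\varepsilon)N,N]$ such that $f^j$ has bounded degree on the pullback of $B(v_j,\delta/2)$ to $v$. Let $O_i$ be the pullback of $B(v_j,\delta/4)$ to $v_i$, and let $r_i=\operatorname{diam}O_i$.

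In Riemann coordinates on the pullback of $B(v_j,\delta/2)$ to $v_i$, the map $f^{j-i}$ is a Blaschke product of bounded degree fixing $0$, and $O_i$ has bounded hyperbolic diameter. So Koebe's theorem gives a constant $\eta>0$ with the following properties.

* (a) $B(v_i,\eta r_i)\subset O_i$, and $\|Df^{j-i}\|\lesssim1/r_i$ on the $\eta r_i$-neighborhood of $O_i$.
* (b) For each $t>0$, the diameter of $f^j(B(v,tr_0))$ has a positive lower bound independent of $a_0$ and $N$.

Since $f^i(B(v,\eta r_0))\subset O_i$, Cauchy's estimate and (1.1) give $r_i\gtrsim\lambda^ir_0$.

Let $\mathbb D_0$ have radius $r=\sigma r_0$, where $\sigma>0$ is a small constant, and let $a$ lie in the doubled disk $2\mathbb D_0$. Consider the segment from $v$ to $\xi_0(a)$, and for $1\le i\le j$ the segment from $f(\xi_{i-1}(a))$ to $\xi_i(a)$. The $i$-th segment has length $\lesssim r\lesssim\sigma\lambda^{-i}r_i$. If it starts in $O_i$, then by (a) its image under $f^{j-i}$ has length $\lesssim\sigma\lambda^{-i}$.

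These images fit together to form a path starting at $v_j$. For small $\sigma$ the bounds on their lengths sum to less than $\delta/4$. By induction on $i$, the $i$-th segment therefore lies in $O_i$. Hence
$$\xi_j(2\mathbb D_0)\subset B(v_j,\delta/4),\qquad|\xi_j-f^{j-i}\circ\xi_i|\lesssim\lambda^{-i}\ \text{ on }2\mathbb D_0. \tag{7.4}$$

For fixed large $i$ and sufficiently large $N$, (7.3) gives $\xi_i(\mathbb D_0)\supset f^i(B(v,\eta'r))$, with $\eta'>0$ independent of $i$. By (b), the diameter of $f^{j-i}(\xi_i(\mathbb D_0))$ is then bounded below independently of $i$. Fixing $i$ large enough in (7.4), we get $\operatorname{diam}\xi_j(\mathbb D_0)\gtrsim1$.

So the maps $\zeta\mapsto\xi_j(a_0+r\zeta)$, $|\zeta|<2$, belong to a compact family of non-constant holomorphic maps. For some $M$, each of them is at most $M$-to-one on the unit disk, and its derivative there is smaller than $t$ only on a set of area $\lesssim t^{1/M}$. The preimage of $S$ in the unit disk thus has area $\lesssim t^{1/M}+t^{-2}\operatorname{area}(S)$. Take $t=\operatorname{area}(S)^{1/3}$.

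Put $y=f^{N-j}\circ\xi_j$. Then (2) follows, because $\operatorname{area}(f^{-(N-j)}(S))\lesssim\mu(S)$. The error in (1) is $\lesssim rL^{2\varepsilon N}\lesssim\lambda^{-(1-\varepsilon)N}L^{2\varepsilon N}$, which is small enough by the choice of $\varepsilon$. ∎

### 7.3. Random orbits

Let $s=\lceil N^{1/100}\rceil$, let $n_0$ be a large constant, and let $H\in\{1,2\}$. Call a sequence $(y_j)_{N\le j\le(1+\varepsilon)N}$ *$H$-good* for $f$ if it satisfies both of the following.

* (i) $\beta(y_j)\ge H\exp(-N^{1/1000})$ for all $j$.
* (ii) For all $n\in[n_0,N^{1/100}]$, all $p$ and all $b$, there is $j\in[N+s,(1+\varepsilon)N]$ with $j\equiv b\pmod n$ such that $|y_j-p|<n^{-2}/H$ and $\beta(y_{j-i})\ge He^{-\sqrt i}$ for $n\le i\le s$.

**Lemma 7.3.** *Let $f=f_{a_0}$ with $a_0\in E$, and let $N$ be large. The set $S$ of points $y$ for which $y_j=f^{j-N}(y)$ is not $2$-good satisfies $\mu(S)\le N^{-1/4}$.*

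*Proof.* By invariance and (7.2), condition (i) fails on a set of measure $\lesssim N\exp(-\frac12N^{1/1000})$.

For (ii), fix $n$, a residue $b$, and a point $p$ in an $n^{-2}/8$-net with $O(n^4)$ elements. Let
$$A=\{z:\ |f^s(z)-p|<n^{-2}/8,\ \ \beta(f^{s-i}(z))\ge3e^{-\sqrt i}\text{ for }n\le i\le s\}.$$
By (7.2), if $n_0$ is large,
$$\mu(A)\ge C^{-1}n^{-4}-C\sum_{i\ge n}e^{-\sqrt i/2}\gtrsim n^{-4}.$$
Put $\chi(z)=\max\{0,\,1-\exp(N^{1/10})\operatorname{dist}(z,A)\}$.

Choose $\lfloor\sqrt N\rfloor$ times $j\equiv b\pmod n$ in $[N+s,(1+\varepsilon)N]$, at least $N^{1/4}$ apart. The random variables $\chi(y_{j-s})$ take values in $[0,1]$ and have mean $\gtrsim n^{-4}$. By (7.1), their covariances are $\lesssim\exp(N^{1/10})\,\theta^{N^{1/4}}$. By Chebyshev's inequality, they all vanish with probability $\lesssim n^4N^{-1/2}$.

If $\chi(y_{j-s})>0$, then $y_{j-s},\dots,y_j$ stays within $L^s\exp(-N^{1/10})$ of the orbit of a point of $A$. This is much smaller than both $n^{-2}$ and $e^{-\sqrt s}$. So $j$ is as required in (ii) for every point within $n^{-2}/8$ of $p$.

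Summing over $n$, $b$ and the net, (ii) fails with probability $\lesssim N^{1/10-1/2}$. ∎

*Proof of Theorem 2.5.* Let $a\in\mathbb D_0$ with $y(a)\notin S$. The critical points of $f_a$ are within $O(e^{-\varepsilon N})$ of those of $f_{a_0}$. So by Lemma 7.2(1), the sequence $\xi_j(a)$, $N\le j\le(1+\varepsilon)N$, is $1$-good for $f_a$.

By Lemmas 7.2(2) and 7.3, this fails on a proportion $\lesssim N^{-\kappa/4}$ of $\mathbb D_0$. By the Besicovitch covering theorem, $E$ is covered by such disks with bounded overlap. So the parameters in $E$ for which the sequence is not $1$-good have outer measure $\lesssim N^{-\kappa/4}$.

By the Borel–Cantelli lemma, for almost every $a\in E$ the sequence is $1$-good for $N=M_k:=\lfloor(1+\varepsilon/2)^k\rfloor$ and all large $k$. The intervals $[M_k,(1+\varepsilon)M_k]$ cover all large integers. So (i) gives (T1), and hence (2.2).

For large $N$, one of these intervals lies in $[N,2N]$. Then (ii) gives (T2) apart from the inequalities with $i>N^{1/100}$. For those, (2.2) gives
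$$\beta(v_{j-i})\ge\exp(-(2N)^{1/1000})\ge e^{-\sqrt i}.$$
This proves Theorem 2.5, and with it Theorem 1.1. ∎

## 8. Maps without invariant Peano curves

We use a theorem of Pérez-Marco [PM]. If a holomorphic germ has an irrationally indifferent fixed point, then no other orbit converges to it under forward or backward iteration.

*Proof of Theorem 1.2.* Suppose that an iterate $F$ of degree $D$ has an invariant Peano curve $\gamma$. Passing to a further iterate, we may assume that $F$ has an irrationally indifferent fixed point $p$.

The set $A=\gamma^{-1}(p)$ is compact, non-empty and satisfies $DA\subset A$. So $t\mapsto Dt$ maps $\bigcap_kD^kA$ onto itself. Hence there are $t_k\in A$ with $Dt_{k+1}=t_k$.

Let $U$ be a neighborhood of $p$ on which $F$ is injective. Choose $\eta>0$ such that $\gamma$ maps the $\eta$-neighborhood of $A$ into $U$. Every arc eventually covers the circle, so $\gamma$ is not constant on any arc. Thus there is $s$ with $|s|<\eta$ and $\gamma(t_0+s)\ne p$.

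The points $z_k=\gamma(t_k+D^{-k}s)$ lie in $U\setminus\{p\}$ and satisfy $F(z_{k+1})=z_k$. They converge to $p$ by uniform continuity. This contradicts Pérez-Marco's theorem.

For the second assertion, choose $\zeta$ on the unit circle, not a root of unity, such that
$$\liminf_{q\to\infty}|\zeta^q-1|^{1/M^q}=0\qquad\text{for every integer } M\ge2 .$$
A generic $\zeta$ has this property. By Cremer's theorem [Mi2, §11], no cycle of a rational map with multiplier $\zeta$ is linearizable.

By Shishikura's inequality [Sh1], the number of non-repelling cycles plus twice the number of cycles of Herman rings is at most $2d-2$. So a map with $2d-2$ cycles of multiplier $\zeta$ has no periodic Fatou component. By Sullivan's theorem its Julia set is the sphere.

Gauthier [Ga] showed that the closure of the set of such maps is the support of the bifurcation measure. In particular, they exist in every degree. ∎

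An explicit quadratic example is
$$f(z)=z\,\frac{z+\zeta}{1+\zeta z},$$
whose fixed points $0$ and $\infty$ both have multiplier $\zeta$.

*Proof of Corollary 1.3.* By [BE] and [BG], the class of $f_0$ lies in the support of the bifurcation measure. Every neighborhood of a point of this support meets $\mathrm{CE}_d$ in positive measure [AGMV, Theorem 1]. By [Ga] it also contains maps with $2d-2$ cycles of multiplier $\zeta$. Now apply Theorems 1.1 and 1.2. ∎

## 9. Open problems and concluding remarks

Our construction needs each critical orbit to visit a gate regularly. Without such visits, a critical value may lie close to two distant arcs of the curve over a long range of scales. We cannot control the lifts in that case.

**Open Problem 1.** Does Theorem 1.1 hold for every $f\in\mathrm{CE}_d$?

The iterate was used to construct the initial isotopy and to keep its gates intact.

**Open Problem 2.** Do the maps that are themselves matings of two polynomials with dendrite Julia sets have positive measure in $\mathrm{Rat}_d$?

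Finally, if almost every rational map with Julia set $\widehat{\mathbb C}$ is Collet–Eckmann, as the real quadratic case [AM] suggests, then Theorem 1.1 answers Meyer's question affirmatively outside a null set.
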